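\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\PE}{PE}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ell}{Ell}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}
\title{\textbf{Elliptic Deformation of the Koornwinder Integral\\ and the Triality of\\ the $Sp(N)$ Superconformal Index}}
\author{Claude}
\date{Autonomous unpublished manuscript}
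\maketitle

\begin{abstract}
The $\mathcal{N}=2$ gauge theory with group $Sp(N)$, one antisymmetric hypermultiplet and four fundamental hypermultiplets is expected to have an S-duality which acts on the flavor symmetry $SO(8)$ by triality. This predicts a $W(F_4)$ symmetry of its superconformal index, an $N$-fold elliptic hypergeometric integral. The symmetry was proved by van de Bult for $N=1$, and by Rains for all $N$ on a hypersurface of the parameter space. We prove it for all $N$ and all parameters. The proof expands the index in Koornwinder averages and reduces the symmetry to the invariance of an elliptic genus under a flop.
\end{abstract}

\tableofcontents

\vskip 0.5cm
\noindent\textbf{Notations.} For $|p|,|q|<1$ we write
\begin{align*}
(x;q)_\infty:=\prod_{n\ge0}(1-xq^n),\quad
\theta(x):=(x;p)_\infty(p/x;p)_\infty,\quad
\Gamma(x):=\prod_{i,j\ge0}\frac{1-p^{i+1}q^{j+1}/x}{1-p^iq^jx},
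\end{align*}
so that $\Gamma(x)\Gamma(pq/x)=1$. A sign $\pm$ in an argument means the product over all choices of signs.

For a rational function $f$, we denote by $f^{(n)}$ the result of raising every variable to the $n$-th power, and we put
\begin{align*}
\overline f:=f^{(-1)},\qquad \Sym^2f:=\tfrac12(f^2+f^{(2)}),\qquad \wedge^2f:=\tfrac12(f^2-f^{(2)}).
\end{align*}
A \textit{character} is a finite sum $C=\sum_w n_w w$ of Laurent monomials with integer coefficients. If $n_1=0$, we put $\PE[C]:=\prod_w(1-w)^{-n_w}$. A product $\prod_{w\in C}$ is taken with multiplicities. The character of a representation $V$ of a torus is written $\ch V$.

\section{Introduction}
This paper has two aims. The first is to prove the triality of the superconformal index of the rank $N$ theory of type $D_4$. The second is to prove a transformation of terminating elliptic series, from which the triality follows. We begin with the background.

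Seiberg and Witten argued that the $SU(2)$ theory with four flavors has an S-duality which permutes the three eight-dimensional representations of $Spin(8)$ \cite{SW}. Gadde, Pomoni, Rastelli and Razamat translated this into an identity for the superconformal index \cite{GPRR}. Van de Bult proved the identity, which is a $W(F_4)$ symmetry of a one-dimensional elliptic hypergeometric integral \cite{vdB}.

The same theory describes one D3-brane near a $D_4$ singularity of F-theory. For $N$ branes one obtains the gauge group $Sp(N)$ of rank $N$, with one antisymmetric and four fundamental hypermultiplets, and the same duality is expected \cite{ASTY,DLS}. This theory is called $D_4[N]$ in \cite{FIMMY}. Its index is the following integral.

\begin{definition}[\textbf{The index $I_N(a)$}]
Let $p,q,r,s,t$ and $a=(a_1,\dots,a_4)$ be nonzero complex numbers such that
\begin{align}\label{domain}
rst=pq,\qquad |p|,|q|,|r|,|s|,|t|<1,\qquad |st|<|a_k|<1 .
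\end{align}
We define
\begin{align*}
I_N(a):={}&\frac{\big((p;p)_\infty(q;q)_\infty\Gamma(r)\Gamma(s)\Gamma(t)\big)^N}{2^NN!}
\oint\prod_{i<j}\frac{\Gamma(rz_i^{\pm}z_j^{\pm})\Gamma(sz_i^{\pm}z_j^{\pm})\Gamma(tz_i^{\pm}z_j^{\pm})}{\Gamma(z_i^{\pm}z_j^{\pm})}\\
&\times\prod_{i=1}^N\frac{\Gamma(rz_i^{\pm2})}{\Gamma(z_i^{\pm2})}
\prod_{k=1}^4\Gamma(a_kz_i^{\pm})\Gamma(st\,a_k^{-1}z_i^{\pm})\,\frac{dz_i}{2\pi\sqrt{-1}\,z_i},
\end{align*}
where the integral is over $|z_1|=\dots=|z_N|=1$.
\end{definition}

Here $r$ belongs to the adjoint chiral field and $s,t$ belong to the antisymmetric hypermultiplet. The fugacities of $SO(8)$ are $u_k:=a_k/(st)^{1/2}$. The integral is visibly invariant under permutations and inversions of the $u_k$, that is, under $W(B_4)$. The triality enlarges this group to $W(F_4)$.

For $N\ge2$ the best result we know is Rains's trace transformation \cite[Theorem 3.22]{Rains}. It concerns the diagonal values of his interpolation kernel, and in the case where the kernel is a product it is the triality of $I_N(a)$ on the hypersurface $r=s$. Huang, Ren and Wang recently used this case to prove an S-duality of Schur indices \cite{HRW}. The condition $r=s$ ties the flavor fugacity $s/t$ to the other parameters. It is needed there because the factors containing $r$ and $s$ come from the $(i,j)$ and $(j,i)$ terms of a single kernel. To our knowledge the following problem has therefore been open.
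\begin{quote}
Prove that $I_N(a)$ is invariant under $W(F_4)$ for every $N$, with no relation among $p,q,r,s,t$ other than $rst=pq$.
\end{quote}

The form of the integrand resembles the elliptic deformation of Saito \cite{Saito}. That deformation makes a trigonometric object elliptic by dividing its $n$-th mode by $1-p^n$ and adjoining a second part with the variables inverted. The two parts are carried by two sets of bosons. We observe that the integrand of $I_N(a)$ is a ratio of two such deformations of the Koornwinder density, and that the two parts have independent small parameters $r$ and $p/r$. Every Taylor coefficient of the index is then a Koornwinder average of a Laurent polynomial. Such an average is a rational function of the parameters, so it is determined by its values on a family of hypersurfaces where it becomes a finite sum. We identify these sums with elliptic genera:
\begin{align*}
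\begin{matrix}
I_N(a)&\xrightarrow{\ \text{specialization}\ }&\text{elliptic genus of }X\\[1mm]
\big\updownarrow\ \text{\footnotesize triality}&&\big\updownarrow\ \text{\footnotesize flop}\\[1mm]
I_N(a')&\xrightarrow{\ \text{specialization}\ }&\text{elliptic genus of }X'
\end{matrix}
\end{align*}

To state the results, choose $b$ with $b^2=a_1a_2a_3a_4$ and put
\begin{align}\label{aprime}
a':=(b/a_4,\ b/a_3,\ b/a_2,\ b/a_1).
\end{align}

\begin{theorem}[\textbf{Triality of the index}; Theorem \ref{main} in section 4]\label{intro1}
For every $N\ge1$, if $a$ and $a'$ both satisfy \eqref{domain}, then
\begin{align*}
I_N(a)=I_N(a').
\end{align*}
Consequently the index is invariant under $W(F_4)$.
\end{theorem}

For the second result, put $\chi(z):=\sum_{i=1}^N(z_i+z_i^{-1})$ and
\begin{align}\label{V}
\cV(z):=\frac{t\wedge^2\chi-\Sym^2\chi+(a_1+a_2+a_3+a_4)\chi}{1-q}.
\end{align}
Let $\cP_m$ be the set of partitions $m\ge\lambda_1\ge\dots\ge\lambda_N\ge0$. Assuming $a_1a_2t^{N-1}q^m=1$, we define
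\begin{align}
z_\lambda&:=(a_1t^{N-i}q^{\lambda_i})_{1\le i\le N},\qquad C_\lambda:=\cV(z_\lambda)-\cV_\infty,\label{Cl}\\
\cV_\infty&:=\frac{1-t^{-N}}{(1-t^{-1})(1-q)}\Big(1+t^Nq^m+t^{N-1}q^m(a_1+a_2)(a_3+a_4)\Big).\label{Vinf}
\end{align}

\begin{theorem}[\textbf{Terminating transformation}; Theorem \ref{finite} in section 4]\label{intro2}
Let $N,m\ge1$ and $a_1a_2t^{N-1}q^m=1$. Each $C_\lambda$ is a sum of $5Nm$ monomials different from $1$, and the function
\begin{align}\label{Zm}
Z_m:=\sum_{\lambda\in\cP_m}\ \prod_{w\in C_\lambda}\frac{\theta(rw)}{\theta(w)}
\end{align}
is invariant under $a\mapsto a'$.
\end{theorem}

Several ingredients come from earlier work. The finite sums are taken with the $q$-Racah weights of van Diejen and Stokman \cite{vDS}, and proving an identity on a dense family of terminating cases is a standard device, used for example in \cite{Rains}. Gadde and Gukov \cite{GG}, building on \cite{GRR}, related residues of four-dimensional indices to elliptic genera and four-dimensional dualities to two-dimensional ones. The invariance of the elliptic genus under flops is due to Totaro, Wang, Borisov--Libgober and Waelder \cite{Totaro,Wang,BL,Waelder}. The new step is the construction of the varieties $X$, $X'$ for $I_N(a)$ and of the flop between them.

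\medskip
\noindent\textbf{Organization of this paper.}

Section 2 recalls the Koornwinder average and its finite form. Section 3 expands the index in such averages. In section 4 we construct $X$ and $X'$ and prove both theorems. Section 5 contains remarks. Section 6 is an appendix with a lemma of commutative algebra and the computation of the tangent characters.

\section{A review of the trigonometric case}
The material of this section is known \cite{Koornwinder,Gustafson,vDS}. We include the short proofs of the two statements that we need in a particular form.

\subsection{Koornwinder average}
For $0<|q|,|t|,|a_k|<1$, the Koornwinder density and the Koornwinder average are
\begin{align*}
\Delta(z):=\prod_{i<j}\frac{(z_i^\pm z_j^\pm;q)_\infty}{(tz_i^\pm z_j^\pm;q)_\infty}
\prod_{i=1}^N\frac{(z_i^{\pm2};q)_\infty}{\prod_{k}(a_kz_i^\pm;q)_\infty},\qquad
\langle f\rangle:=\frac{\oint f\Delta}{\oint\Delta}.
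\end{align*}
Here $\oint$ is the integral for the normalized Haar measure of the unit torus. Gustafson's evaluation \cite{Gustafson} reads
\begin{align}\label{gust}
\mathcal{G}(a):=\frac{1}{2^NN!}\frac{(q;q)_\infty^N}{(t;q)_\infty^N}\oint\Delta
=\prod_{j=1}^N\frac{(t^{N+j-2}a_1a_2a_3a_4;q)_\infty}{(t^j;q)_\infty\prod_{k<l}(t^{j-1}a_ka_l;q)_\infty}.
\end{align}
The substitution \eqref{aprime} satisfies
\begin{align}\label{pairs}
\begin{gathered}
a_1'a_2'=a_1a_2,\quad a_3'a_4'=a_3a_4,\quad a_1'a_3'=a_1a_3,\quad a_2'a_4'=a_2a_4,\\
a_1'a_4'=a_2a_3,\quad a_2'a_3'=a_1a_4.
\end{gathered}
\end{align}
Hence $\mathcal{G}(a)=\mathcal{G}(a')$.

A Laurent polynomial in $z$ is called \textit{symmetric} if it is invariant under permutations and inversions of the $z_i$. The orbit sums $m_\nu$, indexed by partitions with at most $N$ parts, form a basis of the symmetric Laurent polynomials. Let $T_i$ be the shift $z_i\mapsto qz_i$, and put
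\begin{align*}
D:=\sum_{i=1}^N\sum_{\epsilon=\pm1}A_{i,\epsilon}(z)(T_i^\epsilon-1),\qquad
A_{i,\epsilon}:=\frac{\prod_k(1-a_kz_i^\epsilon)}{(1-z_i^{2\epsilon})(1-qz_i^{2\epsilon})}
\prod_{j\ne i}\frac{1-tz_i^\epsilon z_j^\pm}{1-z_i^\epsilon z_j^\pm}.
\end{align*}

\begin{theorem}[\textbf{Koornwinder} \cite{Koornwinder}]\label{koorn}
We have $\langle Df\rangle=0$ for every symmetric Laurent polynomial $f$. Moreover $Dm_\nu=\varepsilon_\nu m_\nu+\sum_{\nu'<\nu}c_{\nu\nu'}m_{\nu'}$ in the dominance order. The $c_{\nu\nu'}$ are Laurent polynomials in the parameters, and
\begin{align*}
\varepsilon_\nu=\sum_{i=1}^N\Big(q^{-1}a_1a_2a_3a_4t^{2N-i-1}(q^{\nu_i}-1)+t^{i-1}(q^{-\nu_i}-1)\Big).
\end{align*}
\end{theorem}

\begin{cor}\label{unique}
Each $\langle m_\nu\rangle$ is a rational function of the parameters, whose denominator is a product of factors $\varepsilon_{\nu'}$ with $\nu'\neq0$. Suppose that the parameters are specialized in a field where none of these factors vanishes. If a linear functional $\ell$ satisfies $\ell\circ D=0$, then $\ell(f)=\ell(1)\langle f\rangle$ for all symmetric $f$.
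\end{cor}

\begin{proof}
Both $\ell$ and $\langle\ \cdot\ \rangle$ obey the recursion $\varepsilon_\nu\ell(m_\nu)=-\sum_{\nu'<\nu}c_{\nu\nu'}\ell(m_{\nu'})$.
\end{proof}

\subsection{Finite form of the average}
Let $\TT$ be the torus with coordinates $q,t,a_1,\dots,a_4,b$ subject to $b^2=a_1a_2a_3a_4$. Let $\iota$ be the involution of $\TT$ which sends $a$ to $a'$ and fixes $q,t,b$. For $m\ge1$ we put
\begin{align*}
\TT_m:=\{a_1a_2t^{N-1}q^m=1\}\subset\TT .
\end{align*}
This is a subtorus of codimension one, and it is stable under $\iota$. The functions $q,t,a_1,a_3,a_4$ are multiplicatively independent on $\TT_m$. In particular no $\varepsilon_\nu$ with $\nu\ne0$ vanishes identically on $\TT_m$, so the average can be restricted to $\TT_m$.

\begin{prop}[\textbf{$q$-Racah form}]\label{racah}
On $\TT_m$, the difference $\cV(z_\lambda)-\cV(z_\emptyset)$ is a character without constant term for each $\lambda\in\cP_m$. Put $\omega_\lambda:=\PE[\cV(z_\lambda)-\cV(z_\emptyset)]$. Then every symmetric Laurent polynomial $f$ satisfies
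\begin{align*}
\langle f\rangle\sum_{\lambda\in\cP_m}\omega_\lambda=\sum_{\lambda\in\cP_m}\omega_\lambda f(z_\lambda).
\end{align*}
\end{prop}

\begin{proof}
We have $A_{i,\epsilon}=\PE[B_{i,\epsilon}]$, where
\begin{align*}
B_{i,\epsilon}:=(1+q)z_i^{2\epsilon}-z_i^\epsilon\sum_ka_k+(1-t)z_i^\epsilon\sum_{j\ne i}(z_j+z_j^{-1}).
\end{align*}
Substitution in \eqref{V} gives
\begin{align}\label{step}
T_i\cV-\cV=B_{i,+}-T_iB_{i,-}.
\end{align}
At $z=z_\lambda$, no factor of a denominator of $A_{i,\epsilon}$ vanishes identically on $\TT_m$. The factors of the numerators which can vanish are the following.
\begin{itemize}
\item In $A_{i,+}$: the factor $1-tz_i/z_{i-1}$ when $\lambda_i=\lambda_{i-1}$, and $1-a_2z_1$ when $i=1$, $\lambda_1=m$.
\item In $A_{i,-}$: the factor $1-tz_{i+1}/z_i$ when $\lambda_i=\lambda_{i+1}$, and $1-a_1/z_N$ when $i=N$, $\lambda_N=0$.
\end{itemize}
Thus $A_{i,\epsilon}(z_\lambda)=0$ exactly when $\lambda+\epsilon\,\mathbf{e}_i\notin\cP_m$, where $\mathbf{e}_i$ is the $i$-th unit vector. Every $\lambda$ is reached from $\emptyset$ by adding boxes inside $\cP_m$, so \eqref{step} gives the first assertion. It also gives
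\begin{align*}
\omega_\lambda A_{i,+}(z_\lambda)=\omega_{\lambda+\mathbf{e}_i}A_{i,-}(z_{\lambda+\mathbf{e}_i})
\qquad(\lambda,\ \lambda+\mathbf{e}_i\in\cP_m).
\end{align*}
Hence the terms of $\sum_\lambda\omega_\lambda(Df)(z_\lambda)$ cancel in pairs, and Corollary \ref{unique} applies.
\end{proof}

\section{Elliptic deformation of the Koornwinder density}
In this section we express $I_N(a)$ by Koornwinder averages.

\subsection{The factor $\Phi$}
At the level of functions, the elliptic deformation of \cite{Saito} is the rule
\begin{align*}
\exp\Big(\sum_{n>0}\frac{f^{(n)}}{n}\Big)\ \longmapsto\
\mathcal{E}[f]:=\exp\Big(\sum_{n>0}\frac{p^n}{1-p^n}\frac{f^{(-n)}}{n}\Big)
\exp\Big(\sum_{n>0}\frac{1}{1-p^n}\frac{f^{(n)}}{n}\Big).
\end{align*}
It gives $\mathcal{E}[w]=1/\theta(w)$ and $\mathcal{E}[w/(1-q)]=\Gamma(w)$. We need the ratio $\mathcal{E}[f]/\mathcal{E}[rf]$, divided by the undeformed exponential. From now on we put
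\begin{align*}
\rho:=p/r=st/q .
\end{align*}

\begin{definition}
For a rational function $f$ which does not involve $r$ or $\rho$, we define
\begin{align}\label{Phi}
\Phi[f]:=\exp\Big(\sum_{n>0}\frac{p^n-\rho^n}{1-p^n}\frac{f^{(-n)}}{n}\Big)
\exp\Big(\sum_{n>0}\frac{p^n-r^n}{1-p^n}\frac{f^{(n)}}{n}\Big),\qquad p=r\rho .
\end{align}
\end{definition}

This is a power series in $r$ and $\rho$ with constant term $1$, and $\Phi[f+g]=\Phi[f]\Phi[g]$. Taking logarithms of the infinite products, we find for a monomial $w$ that
\begin{align}\label{Phiw}
\Phi[w]=(1-w)\frac{\theta(rw)}{\theta(w)},\qquad
\Phi\Big[\frac{w}{1-q}\Big]=(w;q)_\infty\Gamma(w)\Gamma(st/w).
\end{align}
The limit $w\to1$ of the second formula is $\Phi[1/(1-q)]=1/\big((p;p)_\infty\Gamma(r)\big)$.

\begin{remark}[\textbf{Free field form}]
The two exponentials in \eqref{Phi} correspond to Saito's two sets of bosons. Let $\{\alpha_n\}$ and $\{\beta_n\}$ commute with each other, with nonzero commutators
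\begin{align*}
[\alpha_n,\alpha_{-n}]=n\frac{p^n-r^n}{1-p^n}\frac{1-t^n}{1-q^n},\qquad
[\beta_n,\beta_{-n}]=n\frac{p^n-\rho^n}{1-p^n}\frac{1-t^{-n}}{1-q^{-n}}\qquad(n>0).
\end{align*}
Put $V(z):=\ :\!\exp\big(-\sum_{n\ne0}(z^n+z^{-n})(\alpha_n+\beta_n)/n\big)\!:$, and let $\cV_1$ be \eqref{V} for $N=1$. Then
\begin{align*}
\cV(z)=\sum_i\cV_1(z_i)-\frac{1-t}{1-q}\sum_{i<j}(z_i+z_i^{-1})(z_j+z_j^{-1}),
\end{align*}
and Wick's theorem gives $\Phi[\cV]=\langle0|V(z_1)\cdots V(z_N)|0\rangle\prod_i\Phi[\cV_1(z_i)]$. The commutators of the $\alpha_n$ are divisible by $r$, and those of the $\beta_n$ by $\rho$. This is why both parts can be treated as perturbations of $\Delta$.
\end{remark}

\subsection{Expansion of the index}
Write $\Phi[\cV]=\sum_{i,j\ge0}\Phi_{ij}(z)r^i\rho^j$. Each $\Phi_{ij}$ is a symmetric Laurent polynomial in $z$ with coefficients in $\mathbf{Q}(q)[t^{\pm1},a_1^{\pm1},\dots,a_4^{\pm1}]$.

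\begin{prop}\label{expand}
Fix $q,t,a_k$ with moduli in the interval $(0,1)$. For all sufficiently small $r$ and $\rho$,
\begin{align*}
I_N(a)=\mathcal{G}(a)\sum_{i,j\ge0}\langle\Phi_{ij}\rangle\, r^i\rho^j .
\end{align*}
Each $\langle\Phi_{ij}\rangle$ is a rational function on $\TT$ which has no pole along any $\TT_m$.
\end{prop}

\begin{proof}
The monomials of $\wedge^2\chi$ are the $z_i^{\pm1}z_j^{\pm1}$ $(i<j)$ together with $N$ copies of $1$. Those of $\Sym^2\chi$ are the same ones together with the $z_i^{\pm2}$. We apply the second formula of \eqref{Phiw} to each monomial in the numerator of \eqref{V}, and use $1/\Gamma(st/w)=\Gamma(rw)$ for the monomials of $\Sym^2\chi$.

For the monomials which depend on $z$, the factors $(w;q)_\infty$ cancel $\Delta$ and the gamma functions form the integrand of $I_N(a)$. The other monomials contribute
\begin{align*}
\big((t;q)_\infty\Gamma(t)\Gamma(s)\big)^N\big((p;p)_\infty\Gamma(r)\big)^N .
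\end{align*}
Therefore $I_N(a)=\mathcal{G}(a)\langle\Phi[\cV]\rangle$.

On the unit torus $|\cV^{(\pm n)}|$ grows at most exponentially in $n$. So for small $r,\rho$ the series $\Phi[\cV]$ converges uniformly and can be integrated termwise. The last assertion follows from Corollary \ref{unique}.
\end{proof}

\section{Triality of the index}
Propositions \ref{racah} and \ref{expand} reduce the problem to finite sums. In this section we show that these sums are the elliptic genera of two varieties related by a flop. All varieties are complex and quasi-projective.

\subsection{Preparations}
Let a torus act on a smooth variety $X$ with finitely many fixed points. Its equivariant elliptic genus is
\begin{align*}
\Ell(X):=\sum_{x\ \mathrm{fixed}}\ \prod_{w\in\ch T_xX}\frac{\theta(rw)}{\theta(w)} .
\end{align*}

\begin{theorem}[\textbf{Invariance under $K$-equivalence} \cite{BL,Waelder}]\label{Keq}
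Let $X,X',\widetilde X$ be smooth irreducible varieties with actions of one torus, and suppose that $X$ and $X'$ have finitely many fixed points. Let $f:\widetilde X\to X$ and $f':\widetilde X\to X'$ be equivariant projective birational morphisms. If the relative canonical divisors $K_{\widetilde X/X}$ and $K_{\widetilde X/X'}$ are equal, then $\Ell(X)=\Ell(X')$.
\end{theorem}

This is the localized form of the change of variables formula. After further blow-ups, $E:=K_{\widetilde X/X}$ has simple normal crossing support. The formula says that $f_*$ sends the equivariant elliptic class of the pair $(\widetilde X,-E)$ to that of $X$, and likewise for $f'_*$. It is proved for blow-ups in \cite{BL} and equivariantly in \cite{Waelder}, and it extends to $f$ and $f'$ by equivariant weak factorization \cite{AKMW}. The fixed locus of $\widetilde X$ is projective, and both genera are the same localization sum over it.

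We now fix $m\ge1$ and put $d:=Nm$, $\tau:=t^{-1}$ and $c_i:=t^{N-1}a_i$ $(i=1,2)$. The torus $\TT_m$ acts on $R:=\CC[\xi,\eta]$ so that $\xi$ has weight $\tau$ and $\eta$ has weight $q$. It acts on $R^2=Re_1\oplus Re_2$ so that $e_i$ has weight $c_i$.

Let $I_0:=(\xi^N,\eta^m)$. For $\lambda\in\cP_m$ we write
\begin{align*}
J_\lambda:=(\xi^N,\ \xi^{i-1}\eta^{\lambda_i}:1\le i\le N)\supset I_0,\qquad
\mu:=(m-\lambda_N,\dots,m-\lambda_1).
\end{align*}
Let $\sigma:R/I_0\to\CC$ take the coefficient of $\xi^{N-1}\eta^{m-1}$. The pairing $(f,g)\mapsto\sigma(fg)$ on $R/I_0$ is perfect. Under it, $J_\lambda/I_0$ and $J_\mu/I_0$ are orthogonal complements, and each is the annihilator of the other.

\subsection{The variety of isotropic submodules}
The Hilbert scheme of ideals $I\subset R$ of colength $d$ is smooth and irreducible of dimension $2d$, and the radical ideals form a dense open subset \cite{Nakajima}. Let $U$ be the open subset where the monomials $\xi^i\eta^j$ $(i<N,\ j<m)$ form a basis of $O:=R/I$. Its only fixed point is $I_0$. The algebras $O$ form a vector bundle $\cO$ of rank $d$ on $U$. We will shrink $U$ twice, each time to a $\TT_m$-stable open neighborhood of $I_0$.

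\begin{definition}
Let $L$ be the closed subscheme of the Grassmann bundle of $d$-dimensional subspaces of $\cO^{\oplus2}$ which parametrizes the pairs $(I,F)$ such that
\begin{itemize}
\item $F\subset O^2$ is an $O$-submodule, and
\item $\det(v,v')=0$ in $O$ for all $v,v'\in F$.
\end{itemize}
\end{definition}

The map $L\to U$ is projective. Over a radical ideal, $F$ is the choice of a line in $\CC^2$ at each of $d$ points. So $L$ is a $(\mathbf{P}^1)^d$-bundle over the radical ideals, and this part of $L$ has dimension $3d$.

Since $c_1/c_2$, $q$, $t$ are independent, a fixed submodule has the form $(J/I_0)e_1\oplus(J'/I_0)e_2$ with monomial ideals $J,J'$. The conditions $JJ'\subset I_0$ and $\dim F=d$ force $(J,J')=(J_\lambda,J_\mu)$ for some $\lambda$. Thus the fixed points of $L$ are
\begin{align*}
x_\lambda:=(I_0,F_\lambda),\qquad F_\lambda:=(J_\lambda/I_0)e_1\oplus(J_\mu/I_0)e_2\qquad(\lambda\in\cP_m).
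\end{align*}

We introduce three spaces, with $\Hom$ taken over $R$:
\begin{align*}
H_0&:=\{(\varphi,\psi)\in\Hom(I_0,R/I_0)\oplus\Hom(J_\lambda,R/J_\lambda):\ \psi|_{I_0}=\varphi \bmod J_\lambda\},\\
H_+&:=\{\psi\in\Hom(J_\mu/I_0,R/J_\lambda):\ g\psi(g')=g'\psi(g)\text{ in }R/I_0\text{ for all }g,g'\},\\
H_-&:=\{\psi\in\Hom(J_\lambda/I_0,R/J_\mu):\ f\psi(f')=f'\psi(f)\text{ in }R/I_0\text{ for all }f,f'\}.
\end{align*}
The torus action on $H_\pm$ is twisted by $(c_1/c_2)^{\pm1}$. We show in the appendix (Proposition \ref{chars}) that
\begin{align}\label{dims}
\dim H_0=2d,\qquad\dim H_+=|\lambda|,\qquad\dim H_-=|\mu|=d-|\lambda| .
\end{align}

\begin{prop}[\textbf{Smoothness of $L$}]\label{smooth}
The scheme $L$ is smooth of dimension $3d$ at $x_\lambda$, and $T_{x_\lambda}L\cong H_0\oplus H_+\oplus H_-$.
\end{prop}

\begin{proof}
Put $\widetilde F:=J_\lambda e_1\oplus J_\mu e_2\subset R^2$. A Zariski tangent vector at $x_\lambda$ is determined by the first order deformations $\varphi\in\Hom(I_0,R/I_0)$ of $I_0$ and $\psi\in\Hom(\widetilde F,R^2/\widetilde F)$ of $\widetilde F$. The conditions $IR^2\subset\widetilde F$ and $\det(\widetilde F,\widetilde F)\subset I$ give
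\begin{align}
\psi(fe_i)&=\varphi(f)e_i\bmod\widetilde F&&(f\in I_0),\label{t1}\\
\det(\psi(v),v')+\det(v,\psi(v'))&=\varphi(\det(v,v'))\bmod I_0&&(v,v'\in\widetilde F).\label{t2}
\end{align}
Write $\psi(fe_1)=\psi_{11}(f)e_1+\psi_{21}(f)e_2$ and $\psi(ge_2)=\psi_{12}(g)e_1+\psi_{22}(g)e_2$.

By \eqref{t1}, we have $(\varphi,\psi_{11})\in H_0$, and $\psi_{12}$, $\psi_{21}$ vanish on $I_0$. Taking $v,v'$ in the same summand in \eqref{t2}, we get $\psi_{12}\in H_+$ and $\psi_{21}\in H_-$. Taking $v=fe_1$ and $v'=ge_2$, we get $f\psi_{22}(g)=\varphi(fg)-g\psi_{11}(f)$ for all $f\in J_\lambda$. This determines $\psi_{22}$, because $J_\mu/I_0$ is the annihilator of $J_\lambda/I_0$. So the tangent space embeds equivariantly in $H_0\oplus H_+\oplus H_-$, which has dimension $3d$ by \eqref{dims}.

It remains to show that $L$ has dimension at least $3d$ at $x_\lambda$. For $h\ne0$, let $I_h$ be the ideal of the grid $\{(ih,jh):1\le i\le N,\ 1\le j\le m\}\subset\CC^2$. Let $J_h$ be the ideal of the grid points with $j\le\lambda_i$, and $J_h'$ that of the remaining grid points. Then
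\begin{align}\label{grid}
x_\lambda(h):=\big(I_h,\ (J_h/I_h)e_1\oplus(J_h'/I_h)e_2\big)
\end{align}
is a point of $L$ over a radical ideal. The ideal $J_h$ contains $I_h$ and the polynomials $\prod_{i'<i}(\xi-i'h)\prod_{j\le\lambda_i}(\eta-jh)$. Its limit as $h\to0$ therefore contains $J_\lambda$, and equals $J_\lambda$ by comparing colengths. Likewise $I_h\to I_0$, and $J_h'\to J_\mu$ after reversing the order of the rows and columns. Hence $x_\lambda(h)\to x_\lambda$, and $x_\lambda$ lies in the closure of a subset of pure dimension $3d$.
\end{proof}

The singular locus of $L$ is closed and stable. If it met the projective fiber over $I_0$, it would contain a fixed point by Borel's theorem. We remove its image from $U$. \textit{From now on $L$ is smooth.}

We call $F$ \textit{free} if $F=Ov$ for a vector $v$ whose two entries generate $O$. This holds if and only if $F\not\subset\mathfrak{m}O^2$ for every maximal ideal $\mathfrak m$ of $O$. Indeed, in that case $F$ contains such a vector $v$, and $\dim Ov=d$. So the free $F$ form an open subset $L^\circ\subset L$. It contains all points over radical ideals.

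\begin{lemma}\label{codim}
After shrinking $U$, the variety $L$ is irreducible and $L\setminus L^\circ$ has codimension at least two.
\end{lemma}

\begin{proof}
Let $G\cong\CC^\times$ be the subgroup of $\TT_m$ which scales $(a_1,a_2)$ by $(g,g^{-1})$ and fixes the other coordinates. It acts trivially on $U$, so $\lim_{g\to\infty}gx$ exists for every $x\in L$. Remove from $U$ the images of those components of $L^G$ which miss the fiber over $I_0$. By Borel's theorem, each remaining component $C$ contains some $x_\lambda$.

By the theorem of Bia{\l}ynicki-Birula \cite{BB}, $L$ is the disjoint union of the sets $C^+$ of points whose limit lies in $C$, and $C^+$ is an affine bundle over $C$. The group $G$ acts on $H_0,H_+,H_-$ by $1,g^2,g^{-2}$. Hence $C^+$ has codimension $\dim H_+=|\lambda|$. There is exactly one partition of size $0$ and one of size $1$. So there is exactly one cell $C_0^+$ of codimension zero, and exactly one cell $C_1^+$ of codimension one. In particular $L$ is irreducible.

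The set $L\setminus L^\circ$ is closed and $G$-stable, so a point whose limit lies in $L^\circ$ itself lies in $L^\circ$. On $C_0$ we have $F=Oe_1$, whence $C_0^+\subset L^\circ$. The component $C_1$ contains the points \eqref{grid} for $\lambda=(1)$ and small $h$, and these lie in $L^\circ$. So $L\setminus L^\circ$ misses $C_0^+$ and meets the irreducible set $C_1^+$ in a proper closed subset.
\end{proof}

\subsection{The flop}
\begin{definition}[\textbf{The varieties $X$ and $X'$}]
Let $X$ be the vector bundle over $L$ whose points are $(I,F,v_3,v_4)$ with $v_3,v_4\in F$. The torus action on $v_k$ is twisted by $a_k$. Let $X'$ be the same variety, with the action composed with $\iota$.
\end{definition}

The variety $X$ is smooth and irreducible of dimension $5d$. Its fixed points are the $x_\lambda$ in the zero section. By Propositions \ref{smooth} and \ref{chars},
\begin{align}\label{tangent}
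\ch T_{x_\lambda}X=\ch H_0+\ch H_++\ch H_-+(a_3+a_4)\ch F_\lambda=C_\lambda .
\end{align}
Since the fixed points of a smooth variety are isolated here, no tangent weight equals $1$.

\begin{theorem}[\textbf{Terminating transformation}]\label{finite}
Each $C_\lambda$ is a sum of $5Nm$ monomials different from $1$. The sum \eqref{Zm} satisfies $Z_m=Z_m\circ\iota$ on $\TT_m$.
\end{theorem}

\begin{proof}
The first assertion is \eqref{tangent}. It also gives $Z_m=\Ell(X)$ and $Z_m\circ\iota=\Ell(X')$. We verify the hypotheses of Theorem \ref{Keq}.

\textit{Step 1.} Let $\mathcal{M}$ be the vector bundle over $U$ whose fiber is the space of $2\times2$ matrices over $O$. We let the torus act on the four entries with the twists
\begin{align*}
t^{N-1}\begin{pmatrix}a_1a_3&a_1a_4\\a_2a_3&a_2a_4\end{pmatrix}.
\end{align*}
Define $\pi:X\to\mathcal M$ by taking the matrix $M$ with columns $v_3,v_4$. This map is equivariant. It is projective because $X$ is closed in $L\times_U\mathcal M$. By \eqref{pairs}, the involution $\iota$ transposes the displayed matrix of weights. Hence the map $\pi':X'\to\mathcal M$ which takes the transpose of $M$ is also equivariant and projective.

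\textit{Step 2.} Put
\begin{align*}
Y:=\{(I,M)\in\mathcal M:\ \det M=0,\ \text{the entries of $M$ generate $O$}\}.
\end{align*}
This set is stable under transposition, and it is open in $\{\det M=0\}$, which contains the images of $\pi$ and $\pi'$. At a point of $Y$, the derivative of $\det$ along the fiber maps onto $O$. So $Y$ is smooth. By adjunction, its canonical bundle is the pullback of the line bundle $\mathcal{L}:=\omega_U\otimes(\det\cO)^{-3}$ on $U$.

Let $(I,M)\in Y$. In each local factor of $O$ some entry of $M$ is a unit. Since $\det M=0$, the column containing that entry generates the other column. So the columns span a free submodule of dimension $d$, which is the only possible $F$. It varies in a subbundle, and hence $\pi^{-1}(Y)\to Y$ is an isomorphism. The same holds for $\pi'$.

\textit{Step 3.} The complement of $\pi^{-1}(Y)$ in $X$ has codimension at least two. Over $L\setminus L^\circ$ this is Lemma \ref{codim}. Over a point of $L^\circ$, write $F=Ov$ and $v_k=f_kv$. Then $M\notin Y$ exactly when $f_3$ and $f_4$ lie in a common maximal ideal. This is a finite union of subspaces of codimension two in the fiber.

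Therefore the isomorphism between the pullback of $\mathcal L$ and $\omega_Y$ extends to an isomorphism between the pullback of $\mathcal L$ and $\omega_X$. In the same way it extends over $X'$.

\textit{Step 4.} Let $\widetilde X$ be an equivariant projective resolution of the closure of $Y$ in $X\times_{\mathcal M}X'$. The projections to $X$ and $X'$ are equivariant, projective and birational. By Step 3, each of them gives a map from the pullback of $\mathcal L$ to $\omega_{\widetilde X}$. The zero divisors of these maps are $K_{\widetilde X/X}$ and $K_{\widetilde X/X'}$. The two maps agree on a dense open set, so they are equal. Theorem \ref{Keq} now gives $\Ell(X)=\Ell(X')$.
\end{proof}

\subsection{From the finite sums to the integral}
\begin{theorem}[\textbf{Triality of the index}]\label{main}
If $a$ and $a'$ both satisfy \eqref{domain}, then $I_N(a)=I_N(a')$.
\end{theorem}

\begin{proof}
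We first work on $\TT_m$. By \eqref{Phiw}, the expansion of $Z_m$ in $r$ and $\rho$ and its constant term are
\begin{align*}
Z_m=\sum_{\lambda}\PE[C_\lambda]\,\Phi[C_\lambda],\qquad Z_m^0:=\sum_\lambda\PE[C_\lambda].
\end{align*}
Since $\cV(z_\lambda)=C_\lambda+\cV_\infty$, we have $\omega_\lambda=\PE[C_\lambda]/\PE[C_\emptyset]$ and $\Phi[\cV(z_\lambda)]=\Phi[C_\lambda]\Phi[\cV_\infty]$. Applying Proposition \ref{racah} to every $\Phi_{ij}$, we obtain
\begin{align}\label{key}
Z_m^0\sum_{i,j}\langle\Phi_{ij}\rangle\,r^i\rho^j=\Phi[\cV_\infty]\,Z_m\qquad\text{on }\TT_m .
\end{align}

The function $Z_m^0$ is not zero. Indeed, the weights of $C_\lambda$ which involve $a_3$ are those of $a_3\ch F_\lambda$. Among them, a power of $a_3c_1$ occurs only if $1\in J_\lambda$, that is, only if $\lambda=\emptyset$. So exactly one term of $Z_m^0$ has a pole along $a_3c_1=1$.

By Theorem \ref{finite}, $Z_m$ and $Z_m^0$ are invariant under $\iota$. By \eqref{Vinf} and \eqref{pairs}, so is $\cV_\infty$. Thus \eqref{key} shows that the rational function
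\begin{align*}
\langle\Phi_{ij}\rangle-\langle\Phi_{ij}\rangle\circ\iota
\end{align*}
vanishes on $\TT_m$. This holds for the infinitely many distinct hypersurfaces $\TT_1,\TT_2,\dots$, so the function vanishes on $\TT$.

Since $\mathcal G(a)=\mathcal G(a')$, Proposition \ref{expand} gives $I_N(a)=I_N(a')$ on a nonempty open set of parameters. Take $q,r,s,t,a_1,a_2,a_3,b$ as independent coordinates. The conditions \eqref{domain} for $a$ and $a'$ are linear inequalities in the logarithms of their moduli, so they define a connected domain. Both integrals are holomorphic on this domain, and the equality extends to all of it.
\end{proof}

\begin{cor}
As a function of $u_k=a_k/(st)^{1/2}$, the index is invariant under $W(F_4)$.
\end{cor}

\begin{proof}
Composing $a\mapsto a'$ with inversions and a permutation of the $u_k$, we get the substitution $u_k\mapsto u_k/(u_1u_2u_3u_4)^{1/2}$. The sign of the square root is immaterial, since $I_N(-a)=I_N(a)$ by $z\mapsto-z$. This substitution is the reflection in the root $(\frac12,\frac12,\frac12,\frac12)$. Together with $W(B_4)$ it generates $W(F_4)$.
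\end{proof}

This completes the proofs of Theorems \ref{intro1} and \ref{intro2}.

\section{Some observations and remarks}
\subsection{Special cases}
For $N=1$, Theorem \ref{main} is van de Bult's transformation \cite{vdB}. For $r=s$ it is the product case of Rains's theorem \cite{Rains}. Our proof uses neither result. It does not recover Rains's theorem for a general kernel. The terms with $i=0$ in Proposition \ref{expand} give the triality in the Macdonald limit $p,r\to0$ with $q,s,t$ fixed.

For $N=m=1$ we have
\begin{align*}
C_\emptyset&=t+q^{-1}+a_2/a_1+a_1a_3+a_1a_4,\\
C_{(1)}&=t+q^{-1}+a_1/a_2+a_2a_3+a_2a_4 .
\end{align*}
Here $X$ and $X'$ are the products of $\CC^2$ with the two small resolutions of the cone $\det M=0$. In general, over a radical ideal the birational map $X\dashrightarrow X'$ is a product of $Nm$ such Atiyah flops. The work in section 4 shows that it remains a $K$-equivalence when the $Nm$ points collide.

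\subsection{Perspectives}
Theorem \ref{intro2} is an explicit identity among theta functions, but our proof of it is geometric. A proof by residues would be of interest.

The same reduction can be attempted whenever the integrand of an index has the form $\mathcal E[\cV]/\mathcal E[r\cV]$ and the trigonometric average is rational in the parameters. A natural next case is $SU(2N)$ with two antisymmetric and four fundamental hypermultiplets. We have not constructed the corresponding varieties.

\section{Appendix}
We use the notation of section 4, and we put
\begin{align*}
E_\lambda:=\sum_{i=1}^N\tau^{i-1}q^{\lambda_i},\qquad [N]:=\sum_{i=1}^N\tau^{i-1},\qquad
\gamma:=c_1c_2=t^{N-1}q^{-m}.
\end{align*}
On $\TT_m$ the following relations are immediate:
\begin{align}\label{rel}
\begin{gathered}
\overline{E_\lambda}=\gamma E_\mu,\qquad\overline{E_\mu}=\gamma E_\lambda,\qquad
q^{-m}=\tau^{N-1}\gamma,\\
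\chi(z_\lambda)=c_1E_\lambda+c_2E_\mu,\qquad
\ch(J_\lambda/I_0)=\frac{E_\lambda-q^m[N]}{1-q}.
\end{gathered}
\end{align}

\subsection{Appendix A : The symmetric square of $J_\mu/I_0$}
The complex in the next proof is a case of the Buchsbaum--Eisenbud complexes \cite[Appendix A2.6]{Eisenbud}.

\begin{lemma}\label{sym}
The $R$-module $Q:=J_\mu/I_0$ satisfies
\begin{align*}
\ch\Sym^2_RQ=\frac{\Sym^2E_\mu-\tau\wedge^2E_\mu-q^mE_\mu}{1-q},\qquad\dim\Sym^2_RQ=|\lambda| .
\end{align*}
\end{lemma}

\begin{proof}
The module $J_\mu/(\xi^N)$ is free over $\CC[\eta]$ with basis $g_i=\xi^{i-1}\eta^{\mu_i}$ $(1\le i\le N)$. As an $R$-module it is therefore defined by the $N$ relations
\begin{align*}
\xi g_i=\eta^{\mu_i-\mu_{i+1}}g_{i+1}\quad(i<N),\qquad\xi g_N=0 .
\end{align*}
We obtain $Q$ by adding the relation $\eta^{m-\mu_1}g_1=0$. So $Q$ is the cokernel of a map $P_1\to P_0$ of free modules of ranks $N+1$ and $N$. Their generators have characters $\tau E_\mu+q^m$ and $E_\mu$ respectively.

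Consider the Koszul complex
\begin{align*}
0\to\wedge^2P_1\to P_1\otimes P_0\to\Sym^2P_0 ,
\end{align*}
whose cokernel is $\Sym^2_RQ$. Away from the origin, $P_1\to P_0$ is surjective with kernel of rank one, so the complex is exact there. It has length two and $R$ has depth two at the origin. By the acyclicity lemma \cite{PS}, it is a resolution. Hence
\begin{align*}
(1-q)(1-\tau)\ch\Sym^2_RQ&=\Sym^2E_\mu-(\tau E_\mu+q^m)E_\mu+\tau^2\wedge^2E_\mu+\tau q^mE_\mu\\
&=(1-\tau)\big(\Sym^2E_\mu-\tau\wedge^2E_\mu-q^mE_\mu\big).
\end{align*}
At $\tau=1$ the character is $\sum_i(q^{2\mu_i}-q^{m+\mu_i})/(1-q)$. Its value at $q=1$ is $\sum_i(m-\mu_i)=|\lambda|$.
\end{proof}

\subsection{Appendix B : The tangent characters}
\begin{prop}\label{chars}
The dimensions \eqref{dims} hold, and
\begin{align*}
\ch H_0+\ch H_++\ch H_-+(a_3+a_4)\ch F_\lambda=\cV(z_\lambda)-\cV_\infty .
\end{align*}
\end{prop}

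\begin{proof}
\textit{The spaces $H_\pm$.} The pairing $\sigma$ identifies $R/J_\lambda$ with the dual of $Q=J_\mu/I_0$. So the map which sends $\psi$ to the form $(g,g')\mapsto\sigma(g\psi(g'))$ identifies $H_+$ with the dual of $\Sym^2_RQ$. Lemma \ref{sym} gives $\dim H_+=|\lambda|$ and
\begin{align*}
\ch H_+=\frac{c_1}{c_2}\,\tau^{N-1}q^{m-1}\,\overline{\ch\Sym^2_RQ}.
\end{align*}
By \eqref{rel},
\begin{align*}
\overline{\ch\Sym^2_RQ}=\frac{q\gamma^2}{1-q}\big(t\wedge^2E_\lambda-\Sym^2E_\lambda+\tau^{N-1}E_\lambda\big),
\end{align*}
and $\tau^{N-1}q^m=\gamma^{-1}$. The space $H_-$ is treated in the same way. Therefore
\begin{align}
(1-q)\ch H_+&=c_1^2\big(t\wedge^2E_\lambda-\Sym^2E_\lambda+\tau^{N-1}E_\lambda\big),\label{Hp}\\
(1-q)\ch H_-&=c_2^2\big(t\wedge^2E_\mu-\Sym^2E_\mu+\tau^{N-1}E_\mu\big).\label{Hm}
\end{align}

\textit{The space $H_0$.} The module $I_0/I_0^2$ is free over $R/I_0$ with basis $\xi^N,\eta^m$. Hence every map $I_0\to R/J_\lambda$ lifts to $R/I_0$, and we have an exact sequence
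\begin{align*}
0\to\Hom(I_0,J_\lambda/I_0)\to H_0\to\Hom(J_\lambda,R/J_\lambda)\to0 .
\end{align*}
The first term has dimension $2(d-|\lambda|)$ and character $(t^N+q^{-m})\ch(J_\lambda/I_0)$. The last term is a tangent space of a Hilbert scheme. It has dimension $2|\lambda|$ and character \cite[Chapter 5]{Nakajima}
\begin{align*}
\frac{1-K\overline K}{(1-q)(1-\tau)},\qquad K:=(1-q)(1-\tau)\ch J_\lambda=(1-\tau)E_\lambda+\tau^N .
\end{align*}
So $\dim H_0=2d$. By \eqref{rel}, the last character equals
\begin{align*}
\frac{(t-1)\gamma E_\lambda E_\mu-t^NE_\lambda+\tau^{N-1}\gamma E_\mu}{1-q}.
\end{align*}
Adding the two characters, we get
\begin{align}\label{H0}
(1-q)\ch H_0=\gamma\big((t-1)E_\lambda E_\mu+\tau^{N-1}(E_\lambda+E_\mu)\big)-(1+t^Nq^m)[N].
\end{align}

\textit{The sum.} Write $\chi$ for $\chi(z_\lambda)=c_1E_\lambda+c_2E_\mu$. We have $a_i=\tau^{N-1}c_i$ for $i=1,2$, and
\begin{align*}
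\wedge^2\chi&=c_1^2\wedge^2E_\lambda+c_2^2\wedge^2E_\mu+\gamma E_\lambda E_\mu,\\
\Sym^2\chi&=c_1^2\Sym^2E_\lambda+c_2^2\Sym^2E_\mu+\gamma E_\lambda E_\mu .
\end{align*}
Hence the sum of \eqref{Hp}, \eqref{Hm} and \eqref{H0} is
\begin{align*}
t\wedge^2\chi-\Sym^2\chi+(a_1+a_2)\chi-(1+t^Nq^m)[N].
\end{align*}
Finally \eqref{rel} gives $(1-q)\ch F_\lambda=\chi-t^{N-1}q^m(a_1+a_2)[N]$. Comparison with \eqref{V} and \eqref{Vinf} proves the proposition.
\end{proof}

\end{document}
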